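\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\coker}{coker}

\title[Admissible representations with no finite field of definition]{Irreducible admissible mod $p$ representations of non-split $p$-adic groups with no finite field of definition}
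\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mathbf{G}$ be a connected reductive group over $\Qp$ whose adjoint group has an isotropic simple factor that is not split. We construct an irreducible admissible representation of $\mathbf{G}(\Qp)$ over $\Fpb$ which is not defined over any finite field. We also construct continuum many absolutely irreducible admissible representations over a single finite field. There is no condition on $p$. In rank one, we show that supersingular representations are not finitely presented, and we deform their relations one at a time. Parabolic induction then gives the general case.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$. Finiteness theorems for smooth representations of $p$-adic reductive groups often fail when the coefficient field has characteristic $p$. Building on \cite{Le}, Ghate, Le and Sheth \cite{GLS} constructed non-admissible irreducible representations of $\mathrm{GL}_n(F)$ when $p>3$ and the residue field of $F$ is larger than $\mathbb{F}_p$. For $p>7$, the work of Le--Singh \cite{LS}, Huang \cite{Huang} and Kozio\l{} \cite{Koz26} extends this to all split groups other than tori over all $F\neq\Qp$.

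One may hope that these phenomena disappear once admissibility is imposed, as it is in the mod $p$ Langlands program. There are countably many mod $p$ Langlands parameters, and each is defined over a finite field. The irreducible admissible $\Fpb$-representations of $\mathrm{GL}_2(\Qp)$ have both properties \cite{BL,Breuil}. Abe, Henniart, Herzig and Vign\'eras ask in \cite[\S 1]{Questions} whether an irreducible admissible representation is always defined over a finitely generated field, and whether a supercuspidal one with central character of finite order is always defined over a finite field. We show that both answers are negative already over $\Qp$, as soon as an isotropic factor fails to be split.

\begin{theorem}\label{thm:main}
Let $\mathbf{G}$ be a connected reductive group over $\Qp$. Suppose that some isotropic $\Qp$-simple factor of $\mathbf{G}^{\mathrm{ad}}$ is not split.
\begin{enumerate}
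\item There is an irreducible admissible representation of $\mathbf{G}(\Qp)$ over $\Fpb$ which has no model over a finite field.
\item Over a suitable finite field of characteristic $p$, there are $2^{\aleph_0}$ pairwise non-isomorphic absolutely irreducible admissible representations of $\mathbf{G}(\Qp)$.
\end{enumerate}
If $\mathbf{G}$ has semisimple $\Qp$-rank one, these representations can be taken to be supersingular with trivial central character.
\end{theorem}

The hypothesis holds for unitary groups in at least three variables attached to a quadratic field extension of $\Qp$, and for $\mathrm{GL}_n(D)$ with $n\geq 2$ and $D\neq\Qp$ a division algebra. By restriction of scalars, it also holds for every group of positive semisimple rank over a proper finite extension of $\Qp$.

By (2), any map from irreducible admissible representations to Langlands parameters has an uncountable fibre. The representation in (1) is not a subquotient of any admissible representation defined over a finite field (Lemma \ref{lem:descent}). In particular, it does not occur in mod $p$ completed cohomology.

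Some hypothesis is necessary because of $\mathrm{GL}_2(\Qp)$, but Theorem \ref{thm:main} falls short of a complete classification. It says nothing about split simple groups of rank at least two over $\Qp$, such as $\mathrm{PGL}_3$. Moreover, the representations we construct in higher rank are not supersingular.

The proof rests on the following result.

\begin{theorem}\label{thm:fp}
Let $\mathbf{H}\neq\mathrm{SL}_2$ be a simply connected almost $\Qp$-simple group of $\Qp$-rank one. No supersingular representation of $\mathbf{H}(\Qp)$ is a quotient of a finitely presented admissible representation. Every finitely presented irreducible smooth representation of $\mathbf{H}(\Qp)$ over $\Fpb$ is admissible and not supersingular.
\end{theorem}

For $\mathrm{GL}_2(F)$ with $F\neq\Qp$, supersingular representations were shown not to be finitely presented by Hu \cite{Hu12} in equal characteristic, by Schraen \cite{Schraen} for quadratic $F$, and by Wu \cite{Wu} for all $p$-adic $F$. Xu \cite{Xu} gave a sufficient condition for unramified $\mathrm{U}(2,1)$. As in \cite{Schraen,Wu}, we follow Emerton \cite{EmCoh} and study a half-tree through the action of a compact unipotent group and a contracting element. Our argument does not use the structure of the weights, and it allows the unipotent group to be non-abelian. The hypothesis $\mathbf{H}\neq\mathrm{SL}_2$ enters only through the depth of a power series ring.

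To prove Theorem \ref{thm:main} in rank one, we glue injective representations of the two maximal compact subgroups along an Iwahori subgroup. This method is due to Pa\v{s}k\=unas and Breuil--Pa\v{s}k\=unas \cite{Pas,BP}; see \cite{Koz18} for other groups of rank one. Hu \cite{Hu10} observed that changing the gluing can produce a parameter which is invisible in the initial diagram. By Theorem \ref{thm:fp}, new relations keep appearing arbitrarily far out in the tree, and we show that each of them contributes a free scalar. A sequence of scalars also appears in \cite{Le,GLS}, where it is spread over infinitely many copies of one diagram. Here all the scalars are carried by one admissible representation of the Iwahori subgroup.

\subsection*{Notation and convention}
All representations are smooth, with coefficients in a subfield $k$ of $\Fpb$. Since the Iwasawa algebra of a compact $p$-adic Lie group is noetherian, admissible representations are artinian and their subquotients are admissible. A \emph{supersingular} representation is by definition irreducible and admissible. By \cite{AHHV}, an irreducible admissible $\Fpb$-representation is supersingular if and only if it is not a subquotient of the parabolic induction of an irreducible admissible representation of a proper Levi subgroup.

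A representation is \emph{finitely presented} if it is the cokernel of a map between representations compactly induced from finite-dimensional representations of compact open subgroups. A surjection from a finitely generated representation onto a finitely presented one has finitely generated kernel; see \cite{Shotton}.

For a relative root $\alpha$, let $\fg_\alpha$ be the root space. An isotropic $\Qp$-simple adjoint group is split if $\dim\fg_\alpha=1$ for all simple $\alpha$. Indeed, the lines $\fg_{\pm\alpha}$ then generate the Lie algebra. So the centralizer of a maximal split torus acts faithfully on their sum, and is therefore a split torus.

In Sections \ref{sec:fp} and \ref{sec:glue}, the group $\mathbf{H}$ is as in Theorem \ref{thm:fp}, and $H=\mathbf{H}(\Qp)/C$ for a central subgroup $C$. We refer to \cite{Tits} for the following facts. The group $H$ acts on its Bruhat--Tits tree $X$, and $H=K_0*_IK_1$. Here $K_0$ and $K_1$ are the stabilizers of adjacent vertices $x_0$ and $x_1$, both of which are special, and $I=K_0\cap K_1$ has index prime to $p$ in each. The index of $K_n$ is read modulo $2$. A \emph{weight} is a pair consisting of $i\in\{0,1\}$ and an irreducible representation $\sigma$ of $K_i$. We usually write just $\sigma$. There are finitely many weights.

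Choose a maximal split torus whose apartment contains $x_0$. Let $M$ be its centralizer, and let $MN$ and $M\overline{N}$ be the two minimal parabolic subgroups containing $M$. Then $\mathrm{Lie}\,N=\fg_\alpha\oplus\fg_{2\alpha}$, where $\fg_{2\alpha}=[\fg_\alpha,\fg_\alpha]$ is central and may be zero. As $\mathbf{H}\neq\mathrm{SL}_2$, we have
\[
d:=\dim_{\Qp}\fg_\alpha\geq 2.
\]
Fix an element $t$ of the split torus such that $\alpha(t)=q$ is a positive power of $p$. Put $N_0=N\cap K_0$ and $N_j=t^jN_0t^{-j}$. For a representation $\tau$ of $H$, the operator
\[
\Phi=\sum_{n\in N_0/N_1}nt
\]
acts on $\tau^{N_0}$. If $\tau$ is supersingular, then $\Phi$ has no non-zero eigenvalue. Otherwise the ordinary part of $\tau$ would be a non-zero admissible representation of $M$, and by adjunction $\tau$ would be a quotient of a parabolic induction. See \cite[Theorems 3.3.3 and 4.4.6]{Ord1}, and \cite{Vig} for infinite coefficient fields.

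\section{Finitely presented representations}\label{sec:fp}

Let $W$ be a representation of $H$ generated by a finite-dimensional subspace $B$. Put
\[
A_0=k[K_0]B,\qquad A_{n+1}=k[K_{n+1}]A_n .
\]
These finite-dimensional spaces increase and exhaust $W$. Define
\[
P_n=\coker\left(\cInd_I^HA_n\longrightarrow\cInd_{K_n}^HA_n\oplus\cInd_{K_{n+1}}^HA_{n+1}\right),
\]
where the map is the difference of the two natural maps. For $n\geq1$, define the $K_{n+1}$-representation
\[
R_n=\ker\left(k[K_{n+1}]\otimes_{k[I]}(A_n/A_{n-1})\longrightarrow A_{n+1}/A_{n-1}\right).
\]

\begin{lemma}\label{lem:chain}
If $W$ is finitely presented, then $P_n\to W$ is an isomorphism for all large $n$. If $W$ is not finitely presented, then $R_n\neq0$ for infinitely many $n$.
\end{lemma}

\begin{proof}
An $H$-map $P_n\to U$ is the same as a $K_{n+1}$-map $A_{n+1}\to U$ whose restriction to $A_n$ is $K_n$-equivariant. Such a map is determined by this restriction. We thus have surjections $P_{n-1}\to P_n$ with colimit $W$. If $W$ is finitely presented, then $\ker(P_0\to W)$ is finitely generated and dies in some $P_n$.

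Suppose $R_n=0$. Then the kernel of $k[K_{n+1}]\otimes_{k[I]}A_n\to A_{n+1}$ lies in $k[K_{n+1}]\otimes_{k[I]}A_{n-1}$. So every $I$-map on $A_n$ which is $K_{n+1}$-equivariant on $A_{n-1}$ extends to a $K_{n+1}$-map on $A_{n+1}$. Hence $P_{n-1}\to P_n$ is an isomorphism. If this holds for all large $n$, then $W\cong P_n$ for some $n$, and $W$ is finitely presented.
\end{proof}

\begin{lemma}\label{lem:embed}
If $W$ is finitely presented, then there is an admissible representation $\Omega$ of $H$ which is injective as a representation of $I$, together with an $H$-map $W\to\Omega$ which is injective on $B$.
\end{lemma}

\begin{proof}
Choose an even $n$ with $W=P_n$. Choose large integers $a_0,a_1$ with $a_0[K_0:I]=a_1[K_1:I]$, and equivariant embeddings
\[
A_n\hookrightarrow\Omega_0=C^\infty(K_0,k)^{a_0},\qquad A_{n+1}\hookrightarrow\Omega_1=C^\infty(K_1,k)^{a_1}.
\]
As representations of $I$, the spaces $\Omega_0$ and $\Omega_1$ are injective, admissible and isomorphic. Each is the direct sum of an injective envelope of $A_n$ and a complement. The two complements are injective with isomorphic socles, so they are isomorphic. Hence there is an $I$-isomorphism $\Omega_0\cong\Omega_1$ compatible with the two embeddings of $A_n$. It defines an action of $K_0*_IK_1$ on $\Omega=\Omega_0$ and the required map $P_n\to\Omega$.
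\end{proof}

By a \emph{$t$-module} we mean a smooth representation $V$ of $N_0$ with a linear map $t\colon V\to V$ satisfying $t(nv)=(tnt^{-1})t(v)$. Write $t^*V=k[N_0]\otimes_{k[N_1]}V$, where $n\in N_1$ acts on $V$ through $t^{-1}nt$. There is an $N_0$-map
\[
\mu\colon t^*V\to V,\qquad n\otimes v\mapsto n\,t(v).
\]
The map $v\mapsto\sum_{n\in N_0/N_1}n\otimes v$ identifies $V^{N_0}$ with $(t^*V)^{N_0}$. Under this identification, $\mu$ induces the operator $\Phi=\sum nt$ on $V^{N_0}$.

\begin{lemma}\label{lem:nilpotent}
Let $V$ be a $t$-module such that $\ker\mu$, $\coker\mu$ and $V^{N_0}$ are finite-dimensional. If $\Phi$ is nilpotent on $V^{N_0}$, then $V$ is finite-dimensional.
\end{lemma}

\begin{proof}
Let $Z=N_0\cap[N,N]$. It is central in $N_0$, and $t$ acts on $N_0/Z\cong\mathbb{Z}_p^d$ as multiplication by $q$. Put
\[
\Lambda=k[[N_0/Z]]=k[[X_1,\dots,X_d]],
\]
with maximal ideal $\fm$. Let $\varphi$ be the $k$-algebra endomorphism $X_i\mapsto X_i^q$. It is finite and flat. Let $D$ be the linear dual of $V^Z$. Since $D/\fm D$ is dual to $V^{N_0}$, the $\Lambda$-module $D$ is finitely generated.

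As $N_1\cap Z=tZt^{-1}$, the representation $(t^*V)^Z$ is induced from $V^Z$ along multiplication by $q$ on $N_0/Z$. Its dual is therefore $\varphi^*D=\Lambda\otimes_{\Lambda,\varphi}D$. The map $(t^*V)^Z\to V^Z$ has finite-dimensional kernel and cokernel, because $H^1(Z,\ker\mu)$ is finite-dimensional. Dualizing gives a map
\[
\beta\colon D\to\varphi^*D
\]
whose kernel and cokernel have finite length. Its reduction modulo $\fm$ is the transpose of $\Phi$.

We claim that $D$ is finite-dimensional. Suppose not. Then $h(n)=\dim_kD/\varphi^n(\fm)D$ is unbounded. Put $c=\dim_k\coker\beta$. Reducing $\beta$ modulo $\varphi^{n+1}(\fm)$ gives
\[
h(n+1)\geq q^dh(n)-c,\qquad\text{hence}\qquad h(n+1)-c\geq q^d\,(h(n)-c).
\]
So $h(n)$ grows at least like a positive multiple of $q^{dn}$. Since $\varphi^n(\fm)\Lambda\supseteq\fm^{dq^n}$, the module $D$ has Krull dimension $d$. Thus $\Hom_\Lambda(D,\Lambda)\neq0$. Let $e\geq0$ be maximal such that every $\Lambda$-map $D\to\Lambda$ takes values in $\fm^e$.

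Choose $n$ with $\Phi^n=0$, and let $\beta_n\colon D\to(\varphi^n)^*D$ be the $n$-th iterate of $\beta$. Its kernel and cokernel have finite length, and its image lies in $\fm\cdot(\varphi^n)^*D$. Because $d\geq2$, we have
\begin{equation}\label{eq:depth}
\Hom_\Lambda(k,\Lambda)=\Ext^1_\Lambda(k,\Lambda)=0.
\end{equation}
So every $f\colon D\to\Lambda$ has the form $f'\circ\beta_n$. By flat base change, $f'$ lies in $(\varphi^n)^*\Hom_\Lambda(D,\Lambda)$, and hence takes values in $\varphi^n(\fm^e)\Lambda\subseteq\fm^e$. Therefore $f$ takes values in $\fm^{e+1}$. This contradicts the choice of $e$ and proves the claim.

It follows that the dual $V^\vee$ of $V$ is finitely generated over the commutative noetherian ring $k[[Z]]$. Let $\mathfrak{p}$ be a prime in its support, and let $r>0$ be the dimension of the fibre of $V^\vee$ at $\mathfrak{p}$. The group $N_0$ acts linearly on this fibre. A commutator $z$ of two elements of $N_0$ acts by a scalar and has determinant $1$, so $z^r-1\in\mathfrak{p}$. These elements $z^r$ topologically generate an open subgroup of $Z$. Hence $\mathfrak{p}$ is the maximal ideal, and $V^\vee$ has finite length.
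\end{proof}

\begin{proposition}\label{prop:ordinary}
Let $k=\Fpb$, and let $W$ be an admissible finitely presented representation of $H$. If $\tau$ is an infinite-dimensional quotient of $W$, then $\Phi$ has a non-zero eigenvalue on $\tau^{N_0}$. In particular, $W$ has no supersingular quotient.
\end{proposition}

\begin{proof}
We first note that $\Phi$ is locally finite on $W^{N_0}$. Any vector of $W^{N_0}$ is fixed by $J'=N_0J$ for some congruence subgroup $J$ which is normal in $K_0$, has an Iwahori factorization, and satisfies $t^{-1}(J\cap\overline{N})t\subseteq J$. The map $N_0/N_1\to J'/(J'\cap tJ't^{-1})$ is bijective. So $\Phi$ preserves the finite-dimensional space $W^{J'}$.

By Lemma \ref{lem:chain}, $W=P_n$ for some $n$. In other words, $W=H_0(X,\cA)$ for an equivariant system of finite-dimensional subspaces $\cA_y,\cA_e\subseteq W$, indexed by the vertices and edges of $X$, with $\cA_e\subseteq\cA_y$ for $y\in e$. For every subtree $Y$, the map $H_0(Y,\cA)\to W$ is injective. Indeed, suppose a $1$-chain is not supported on $Y$. An edge of its support at maximal distance from $Y$ shows that its boundary is not supported on $Y$ either.

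Now let $Y$ be the subtree of vertices whose ray towards the end fixed by $N$ passes through $x_0$. It is stable under $N_0$ and $t$, and $X=\bigcup_jt^{-j}Y$. Let $\ell$ be the distance from $x_0$ to $tx_0$. The group $N$ acts transitively on the other ends. So the subtrees $ntY$, for $n\in N_0/N_1$, are disjoint and contain all vertices of $Y$ at distance at least $\ell$ from $x_0$. Thus
\[
V=H_0(Y,\cA)=\sum_{y\in Y}\cA_y
\]
is a $t$-module with $W=\bigcup_jt^{-j}V$. Its map $\mu$ is the natural map $H_0(\bigsqcup_nntY,\cA)\to H_0(Y,\cA)$. Only finitely many cells of $Y$ lie outside $\bigsqcup_nntY$, so $\ker\mu$ and $\coker\mu$ are finite-dimensional.

We next show that $V^{N_0}$ is finite-dimensional. Let $S_r$ be the set of vertices of $Y$ at distance $r$ from $x_0$, and let $V_r$ be the sum of the $\cA_y$ for $y\in S_0\cup\dots\cup S_r$. For $y\neq x_0$, let $e(y)$ be the edge from $y$ towards $x_0$. For $r\geq1$ we have
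\[
V_r/V_{r-1}=\bigoplus_{y\in S_r}\cA_y/\cA_{e(y)},\qquad S_{r+\ell}=\bigsqcup_{n\in N_0/N_1}ntS_r .
\]
So if an $N_0$-invariant vector $v$ lies in $V_r\setminus V_{r-1}$ with $r\geq1$, then $\Phi v$ lies in $V_{r+\ell}\setminus V_{r+\ell-1}$. Iterating this contradicts local finiteness. Therefore $V^{N_0}\subseteq\cA_{x_0}$.

Let $U\subseteq V^{N_0}$ be the largest subspace on which $\Phi$ is bijective. The formula
\[
\mathbf{1}_{nN_j}\otimes u\longmapsto nt^j\Phi^{-j}u
\]
defines an $N_0$-map $C^\infty(N_0,k)\otimes U\to V$. It is injective on $N_0$-invariants, hence injective. Its image $V'$ is a $t$-submodule on which $\mu$ is bijective, and $V'$ is an injective representation of $N_0$. Thus $(V/V')^{N_0}=V^{N_0}/U$, and $V/V'$ satisfies the hypotheses of Lemma \ref{lem:nilpotent}. So $V/V'$ is finite-dimensional.

Suppose that $U$ maps to zero in $\tau$. Then the image of $V$ in $\tau$ is finite-dimensional and $t$-stable, hence also stable under $t^{-1}$. It is therefore all of $\tau$, contrary to assumption. This proves the first assertion.

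A finite-dimensional irreducible representation of $H$ is trivial on $N$, so it embeds in a parabolic induction. Supersingular representations are therefore infinite-dimensional, and the last assertion follows.
\end{proof}

\begin{remark}
The inequality $d\geq2$ was used only in \eqref{eq:depth}. For $\mathrm{SL}_2(\Qp)$ one has $\Lambda=k[[X_1]]$ and $\Ext^1_\Lambda(k,\Lambda)\neq0$. This leaves room for the finitely presented supersingular representations found in \cite{Breuil}.
\end{remark}

\section{Deforming the relations}\label{sec:glue}

Let $\sigma$ be a weight of $K_i$ over $\Fpb$. Since $\mathbf{H}$ is simply connected of rank one, the Satake isomorphism \cite{HV} shows that $\End_H(\cInd_{K_i}^H\sigma)$ is a polynomial ring $\Fpb[T]$. We choose $T$ so that the supersingular character is $T\mapsto0$, and we put
\[
Q_\sigma=(\cInd_{K_i}^H\sigma)/T .
\]
Every irreducible admissible quotient of $Q_\sigma$ is supersingular \cite{AHHV}; see also \cite[\S2]{Questions}. For the rest of this section, $k$ is either $\Fpb$ or a finite field over which all the weights and their operators $T$ are defined. The following argument goes back to \cite{BL}.

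\begin{lemma}\label{lem:universal}
The natural map $\sigma\to Q_\sigma$ is injective.
\end{lemma}

\begin{proof}
Write $\cInd_{K_i}^H\sigma=\bigoplus_x\sigma_x$, where $x$ runs over the orbit of $x_i$. For an edge $e$ at $x$, let $U_e$ be the unipotent radical of the corresponding Borel subgroup of the finite reductive quotient at $x$. The space $(\sigma_x)_{U_e}$ is a line. For any other edge $e_0$ at $x$, the map $\sigma_x^{U_{e_0}}\to(\sigma_x)_{U_e}$ is bijective; see \cite{HV}. Consequently
\begin{equation}\label{eq:outward}
\sigma_x\longrightarrow\bigoplus_{e\neq e_0}(\sigma_x)_{U_e}
\end{equation}
is injective, since its kernel is $U_{e_0}$-stable and has no non-zero invariants.

Let $r\geq1$ be the largest distance between vertices $x,y$ for which the component $T_{yx}\colon\sigma_x\to\sigma_y$ is non-zero. The stabilizer of $x$ is transitive on each sphere about $x$, so $T_{yx}\neq0$ whenever the distance is $r$. If $e$ is the first edge from $x$ towards $y$, then $U_e$ is the image of a subgroup which fixes $x$ and $y$ and acts trivially on $\sigma_y$. So $T_{yx}$ induces an injection of the line $(\sigma_x)_{U_e}$.

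Let $f\neq0$ in $\cInd_{K_i}^H\sigma$, and let $x$ be a vertex of its support at maximal distance $m$ from $x_i$. By \eqref{eq:outward}, there is a vertex $y$ at distance $r$ from $x$ and $m+r$ from $x_i$ with $T_{yx}f_x\neq0$. No other vertex of the support is within distance $r$ of $y$. Hence $(Tf)_y\neq0$, and $Tf\notin\sigma_{x_i}$.
\end{proof}

Apply Lemma \ref{lem:embed} to $\bigoplus_\sigma Q_\sigma$, where the sum is over all weights. We obtain an admissible representation $(\rho_0,\Omega)$ of $H$ which is injective over $I$. For each weight $\sigma$, it contains a copy $s_\sigma$ of $\sigma$ which generates a quotient of $Q_\sigma$.

Let $\cX$ be the set of all actions of $H$ on $\Omega$ which agree with $\rho_0$ on $I$. For every $\rho\in\cX$, the representation $(\rho,\Omega)$ is smooth and admissible. It is also injective over $K_0$ and $K_1$, because $[K_i:I]$ is prime to $p$. For a finite-dimensional subspace $E\subseteq\Omega$, put
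\[
\cX(\rho,E)=\{\rho'\in\cX:\rho'(g)|_E=\rho(g)|_E\text{ for all }g\in K_0\cup K_1\}.
\]
These sets form a basis of a topology on $\cX$. We use two properties of it.
\begin{enumerate}
\item[(a)] For $x\in k[H]$ and $v\in\Omega$, the map $\rho\mapsto\rho(x)v$ is locally constant. Indeed, $x$ is a combination of words in $K_0\cup K_1$, and evaluating these on $v$ involves only finitely many vectors.
\item[(b)] Suppose that the spaces $E_n$ increase and exhaust $\Omega$, and that $\rho_{n+1}\in\cX(\rho_n,E_n)$ for all $n$. Then the sets $\cX(\rho_n,E_n)$ have a common point. Indeed, for $g\in K_0\cup K_1$ and $v\in\Omega$, the sequence $\rho_n(g)v$ is eventually constant. The limits define actions of $K_0$ and $K_1$ which agree with $\rho_0$ on $I$.
\end{enumerate}

\begin{lemma}\label{lem:perturb}
Let $\rho\in\cX$, and suppose that $v\in\Omega$ generates a subrepresentation $W$ which is not finitely presented. Let $E\subseteq\Omega$ be finite-dimensional. Then there are a weight $(i,\sigma)$, a non-zero vector $w\in\sigma$ and an element $x\in k[H]$ with the following property. For every $K_i$-map $s\colon\sigma\to(\rho,\Omega)$, there is $\rho'\in\cX(\rho,E)$ such that
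\[
\rho'(x)v=s(w).
\]
\end{lemma}

\begin{proof}
Choose a finite-dimensional $I$-stable subspace $E'$ which contains $\rho(K_0)E$, $\rho(K_1)E$, and the socles of $\Omega$ for $I$, $K_0$ and $K_1$. Form the spaces $A_n$ and $R_n$ of Section \ref{sec:fp} with $B=kv$. By Lemma \ref{lem:chain}, there is $n\geq1$ such that $R_n\neq0$ and $E'\cap W\subseteq A_{n-1}$. Put $K=K_{n+1}$, and note that $A_{n-1}$ is $K$-stable.

Let $\sigma\subseteq R_n$ be an irreducible $K$-subrepresentation, and choose
\[
0\neq w=\sum_jg_j\otimes\overline{a}_j\in\sigma,\qquad g_j\in K,\ a_j\in A_n .
\]
Then $b=\sum_j\rho(g_j)a_j$ lies in $A_{n-1}$. By the definition of $A_n$, there are $y_j,y\in k[H]$ with $\rho(y_j)v=a_j$ and $\rho(y)v=b$, whose evaluation applies elements of $K$ only to vectors of $A_{n-1}$. Put
\[
x=\sum_jg_jy_j-y .
\]

Now let $s\colon\sigma\to\Omega$ be given. As $\Omega$ is injective over $K$, the map $s$ extends to $k[K]\otimes_{k[I]}(A_n/A_{n-1})$. By Frobenius reciprocity, we get an $I$-map $\varepsilon\colon A_n/A_{n-1}\to\Omega$ with
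\[
\sum_j\rho(g_j)\varepsilon(a_j)=s(w).
\]
Our choice of $n$ gives $A_n/A_{n-1}=(E'+A_n)/(E'+A_{n-1})$. So $\varepsilon$ extends to an $I$-endomorphism of $\Omega$ which vanishes on $E'+A_{n-1}$. The map $\theta=1+\varepsilon$ is the identity on the $I$-socle, hence injective. It preserves the finite-dimensional space of invariants of each open subgroup of $I$, hence it is bijective.

Define $\rho'\in\cX$ by
\[
\rho'(g)=\rho(g)\quad(g\in K_n),\qquad\rho'(g)=\theta^{-1}\rho(g)\theta\quad(g\in K).
\]
Since $\theta$ fixes $E'$ pointwise, we have $\rho'\in\cX(\rho,E)$. Since $\theta$ fixes $A_{n-1}$ pointwise, the two actions of $K$ agree on $A_{n-1}$. So $\rho'(y_j)v=a_j$ and $\rho'(y)v=b$. Finally $s(w)$ lies in the $K$-socle, hence in $E'$, and we obtain
\[
\rho'(x)v=\theta^{-1}\Big(\sum_j\rho(g_j)(a_j+\varepsilon(a_j))\Big)-b=\theta^{-1}(b+s(w))-b=s(w).\qedhere
\]
\end{proof}

We have no control over the weight which appears in Lemma \ref{lem:perturb}. This is why $\Omega$ was chosen to contain a copy $s_\sigma$ of every weight.

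\begin{proposition}\label{prop:rankone}
If $k=\Fpb$, then $H$ has an irreducible admissible representation with no model over a finite field. If $k$ is finite, then $H$ has $2^{\aleph_0}$ pairwise non-isomorphic irreducible admissible representations over $k$.
\end{proposition}

\begin{proof}
For $\rho\in\cX$, let $W_\rho(\sigma)$ be the subrepresentation generated by $s_\sigma$. By (a), there is an open neighbourhood $\cU$ of $\rho_0$ such that, for all $\rho\in\cU$ and all weights $(i,\sigma)$, the action of $K_i$ on $s_\sigma$ is unchanged and $W_\rho(\sigma)$ is a quotient of $Q_\sigma$. Then $W_\rho(\sigma)\otimes_k\Fpb$ has an irreducible quotient, which is admissible and hence supersingular. By Proposition \ref{prop:ordinary}, $W_\rho(\sigma)$ is not finitely presented.

Write $\sigma\succeq_\rho\sigma'$ if $s_{\sigma'}\subseteq W_\rho(\sigma)$. This is a preorder on the finite set of weights, and by (a) each condition $\sigma\succeq_\rho\sigma'$ is open in $\rho$. Choose a point of $\cU$ at which the number of related pairs is maximal. After shrinking $\cU$ around this point, the preorder does not depend on $\rho\in\cU$. Denote it by $\succeq$. Fix a weight $\sigma$ which is minimal, in the sense that $\sigma\succeq\sigma'$ implies $\sigma'\succeq\sigma$. Fix $0\neq v\in s_\sigma$ and put $W_\rho=W_\rho(\sigma)=\rho(k[H])v$.

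We shrink $\cU$ once more, applying (a) to a basis of each $s_{\sigma'}$, so that the following holds. If $\sigma\succeq\sigma'$ and $0\neq u\in s_{\sigma'}$, then there is $y_u\in k[H]$ with $\rho(y_u)v=u$ for all $\rho\in\cU$. By minimality of $\sigma$, such a vector $u$ generates $W_\rho$.

Let $\cX(\rho,E)\subseteq\cU$. Apply Lemma \ref{lem:perturb} to $v$, and let $\sigma'$ be the resulting weight. Take for $s$ the scalar multiples of a fixed isomorphism $\sigma'\cong s_{\sigma'}$. We obtain $x\in k[H]$ and $0\neq u\in s_{\sigma'}$ such that, for every $\lambda\in k$, some $\rho'\in\cX(\rho,E)$ satisfies $\rho'(x)v=\lambda u$. The case $\lambda=1$ shows that $\sigma\succeq\sigma'$. Thus for every $\lambda\in k$ the relation
\[
\rho'(x)v=\lambda\,\rho'(y_u)v
\]
holds on a non-empty basic open subset of $\cX(\rho,E)$.

We now repeat this step, enlarging the finite-dimensional subspaces so that they exhaust $\Omega$. At the $n$-th step we obtain elements $x_n,y_n\in k[H]$ which depend only on the earlier choices, and we are free to choose $\lambda_n\in k$. By (b), the resulting open sets have a common point $\rho_\infty$. Let $\tau$ be an irreducible quotient of $W_{\rho_\infty}$, and let $\overline v\neq0$ be the image of $v$. Then $\tau$ is admissible. Since $\rho_\infty(y_n)v$ generates $W_{\rho_\infty}$, we have
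\begin{equation}\label{eq:scalars}
x_n\overline v=\lambda_n\,y_n\overline v,\qquad y_n\overline v\neq0\qquad(n\geq1).
\end{equation}

Suppose $k=\Fpb$. Let $k_n$ be the finite field generated by the coefficients of $x_n$ and $y_n$. Choose $\lambda_n$ of degree greater than $n$ over $k_n$. Assume that $\tau$ has a model over a finite field $k_0$. After enlarging $k_0$, we may suppose that the model contains $\overline v$. Then \eqref{eq:scalars} gives $\lambda_n\in k_0k_n$ for all $n$. This is impossible for $n\geq[k_0:\mathbb{F}_p]$.

Suppose $k$ is finite. Carry out the construction for all sequences $(\lambda_n)$ with values in $\{0,1\}$, making the same auxiliary choices for as long as two sequences agree. If two sequences first differ at $n$, they give the same $x_n$ and $y_n$. By \eqref{eq:scalars}, the corresponding pairs $(\tau,\overline v)$ are not isomorphic. An irreducible representation over $k$ has only countably many vectors, so we obtain $2^{\aleph_0}$ isomorphism classes of representations $\tau$.
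\end{proof}

\section{Proofs of main theorems}

\begin{proof}[Proof of Theorem \ref{thm:fp}]
Take $C=1$. The first assertion is part of Proposition \ref{prop:ordinary}. By Lemma \ref{lem:embed}, a finitely presented irreducible representation has a non-zero map to an admissible representation, so it is admissible. It is not supersingular by the first assertion.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $\Pi$ be an admissible representation of a $p$-adic Lie group over a finite field $k$. Then $\Pi$ has only countably many isomorphism classes of irreducible subquotients. The same holds for $\Pi\otimes_k\Fpb$, and each of its irreducible subquotients has a model over a finite field.
\end{lemma}

\begin{proof}
Since $\Pi$ is artinian, it has an exhaustive well-ordered increasing filtration, continuous at limit ordinals, with irreducible graded pieces. There are countably many pieces because $\Pi$ has countable dimension. Every irreducible subquotient of $\Pi$, or of $\Pi\otimes_k\Fpb$, is a subquotient of one graded piece $\pi$, or of $\pi\otimes_k\Fpb$.

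As $\pi$ is admissible, its endomorphism ring is a finite division ring, hence a finite field $k'$. By the density theorem, $\pi$ is absolutely irreducible over $k'$. So $\pi\otimes_k\Fpb$ is a finite direct sum of irreducible representations defined over $k'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By hypothesis, there is a simple relative root $\alpha$ of $\mathbf{G}$ with $\dim\fg_\alpha\geq2$. Let $\mathbf{P}=\mathbf{L}\mathbf{U}$ be the standard parabolic subgroup whose Levi subgroup has $\alpha$ as its only simple root. Write $G$, $P$, $L$ and $U$ for the groups of $\Qp$-points.

The group $\mathbf{L}^{\mathrm{ad}}$ has a unique isotropic simple factor. Let $\mathbf{H}$ be its simply connected cover. Then $\mathbf{H}$ has rank one and is not $\mathrm{SL}_2$. Let $H$ be the quotient of $\mathbf{H}(\Qp)$ by its centre. It is an open normal subgroup of finite index in $\mathbf{H}^{\mathrm{ad}}(\Qp)$. The map $L\to\mathbf{H}^{\mathrm{ad}}(\Qp)$ is open, and its image $\overline L$ contains $H$.

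Let $\tau$ be an irreducible admissible representation of $H$ over $k$. Choose an irreducible subrepresentation $\tau'$ of the admissible representation $\Ind_H^{\overline L}\tau$, and inflate it to $L$. Then choose an irreducible subrepresentation $\pi$ of the admissible representation $\Ind_P^G\tau'$. Frobenius reciprocity gives surjections
\begin{equation}\label{eq:recover}
\pi_U\twoheadrightarrow\tau',\qquad\tau'|_H\twoheadrightarrow\tau .
\end{equation}
The functor of $U$-coinvariants commutes with extension of scalars. Over a finite field, it preserves admissibility \cite[\S3.6]{Ord2}.

For (1), take $k=\Fpb$ and let $\tau$ be given by Proposition \ref{prop:rankone}. Suppose that $\pi$ has a model over a finite field. Then $\pi_U$ has an admissible model over that field. Applying Lemma \ref{lem:descent} to the two surjections in \eqref{eq:recover}, we find that $\tau'$, and then $\tau$, has a model over a finite field. This is a contradiction.

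For (2), take $k$ finite as in Section \ref{sec:glue}. By \eqref{eq:recover} and Lemma \ref{lem:descent}, a given $\pi$ arises from only countably many $\tau$. Proposition \ref{prop:rankone} therefore gives $2^{\aleph_0}$ irreducible admissible representations $\pi$ over $k$. Each is absolutely irreducible over the finite field $\End_G(\pi)$. A set of cardinality $2^{\aleph_0}$ is not a countable union of smaller sets, so one finite field occurs $2^{\aleph_0}$ times.

Finally, suppose that $\mathbf{G}$ has semisimple rank one. Then $L=G$ and $\pi=\tau'$ has trivial central character. A proper Levi subgroup of $G$ is compact modulo its centre. Its irreducible admissible $\Fpb$-representations are finite-dimensional and factor through finitely generated discrete quotients. Hence there are countably many of them, and each is defined over a finite field. By Lemma \ref{lem:descent}, the same two statements hold for the irreducible admissible representations of $G$ which are not supersingular. So the representation in (1) is supersingular, and so are all but countably many of those in (2).
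\end{proof}

\begin{remark}
A finitely presented representation over $\Fpb$ has a model over a finite field, and there are only countably many such representations. So either conclusion of Theorem \ref{thm:main} for $\mathrm{GL}_n(\Qp)$, $n\geq3$, would require an irreducible admissible representation which is not finitely presented. We do not know whether one exists. Our method cannot supply one, because every root space of this group has dimension one.
\end{remark}

\end{document}
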